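# A counterexample to the Lyons–Sullivan conjecture, and a Liouville characterization of virtually nilpotent groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lyons and Sullivan conjectured in 1984 that a regular cover of a closed Riemannian manifold has a non-constant positive harmonic function if and only if its deck group has exponential growth. We disprove this. We exhibit groups of intermediate growth for which every such cover carries a non-constant positive harmonic function, for every metric and, more generally, for every bracket-generating diffusion operator with drift. We then show that, for symmetric random walks with finite moments of all orders, the correct dividing line is virtual nilpotence.

## 1. Introduction

Kogoj, Pinchover and Polidoro [KPP] proved that on a Carnot group positive harmonic functions are constant, and positive ancient solutions of the heat equation do not depend on the commutator variables. Their last open problem asks for such theorems on manifolds with a cocompact group action, and they "expect that the acting group should be nilpotent". The underlying question, which groups force a Liouville theorem for positive solutions, goes back to Margulis [M], Lyons–Sullivan [LS] and Lin–Pinchover [LP].

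**Conjecture** ([LS, p. 305]; see [P, §1]). *Let $M\to N$ be a regular Riemannian cover of a closed manifold, with deck group $\Gamma$. Then $M$ has a non-constant positive harmonic function if and only if $\Gamma$ has exponential growth.*

For a probability measure $\mu$ on a finitely generated group, put $P_\mu h(x)=\sum_g\mu(g)h(xg)$. The function $h$ is *$\mu$-harmonic* if $P_\mu h=h$. We call $\mu$ *admissible* if it is symmetric and its support generates the group. Word length is written $|g|$. Manifolds and covers are connected.

### Previous results

* For virtually nilpotent $\Gamma$, positive harmonic functions are constant, both on covers and for admissible measures [M, LS].
* For $\Gamma$ of exponential growth, non-constant ones exist. This is due to Bougerol–Élie [BoE] for linear groups, to Amir–Kozma [AK] for finitely supported walks, and to Polymerakis [P] for covers. See also [MST]. Thus the "if" half of the conjecture holds.
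* The case of intermediate growth was left open in [AK, P]. To my knowledge it had not been decided for any such group, either for covers of closed manifolds or for finitely supported admissible measures.
* Frisch, Hartman, Tamuz and Vahidi Ferdowsi [FHTV] showed that every finitely generated group that is not virtually nilpotent has an admissible measure with a non-constant *bounded* harmonic function. On a group of subexponential growth, such a measure must have infinite first moment, by the entropy criterion [KV].

### New results

A *Hörmander diffusion operator* on a closed manifold $N$ is an operator
$$L=\sum_{j=1}^qX_j^2+X_0,$$
where the $X_j$ are smooth vector fields and $X_1,\dots,X_q$ are bracket-generating. Every Laplace–Beltrami operator has this form. We also write $L$ for its lift to a cover.

**Theorem A.** *There is a finitely generated group $W$ of intermediate growth, whose balls of radius $n$ have at most $\exp(Cn^{0.84})$ elements, with the following properties.*

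1. *For every regular cover $M\to N$ of a closed manifold with deck group $W$, and every Hörmander diffusion operator $L$ on $N$, the equation $Lh=0$ has a non-constant positive solution on $M$.*
2. *Every finitely supported probability measure whose support generates $W$ as a semigroup has a non-constant positive harmonic function.*

*There is also a finitely generated torsion group of intermediate growth with properties 1 and 2.*

Every finitely generated group is the deck group of a cover of a closed hyperbolic surface. Hence **the Lyons–Sullivan conjecture is false**, already for hyperbolic surfaces.

The second theorem concerns all finitely generated groups.

**Theorem B.** *For a finitely generated group $\Gamma$, the following are equivalent.*

1. *$\Gamma$ is virtually nilpotent.*
2. *For every admissible $\mu$ with $\sum_g|g|^k\mu(g)<\infty$ for all $k$, every positive $\mu$-harmonic function is constant.*
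3. *For every admissible $\mu$ with a finite exponential moment and every $\kappa>0$, each positive solution of $P_\mu h=(1+\kappa)h$ is left-invariant under the commutator subgroup of some finite-index subgroup of $\Gamma$.*

The functions $e^{\kappa t}h(x)$ in condition 3 are the separated ancient solutions of $\partial_tu=(P_\mu-I)u$. So condition 3 is the random-walk form of the Liouville-type theorem of [KPP], and Theorem B confirms their expectation in this setting.

**Corollary C.** *The first Grigorchuk group has an admissible measure $\mu$ with a non-constant positive harmonic function, such that $\sum_ge^{|g|^\beta}\mu(g)<\infty$ for every $0<\beta<\alpha_0$. Here $\alpha_0\approx0.767$ is the growth exponent of the group.*

The measures constructed for Theorem B and Corollary C are not finitely supported. I do not settle whether finitely supported measures suffice in Theorem B [T, Question 8.5], nor the case of simple random walk on the Grigorchuk group [AK].

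Theorem A combines the permutational wreath products of Bartholdi–Erschler [BE] with the classical link between ends and positive harmonic functions (compare [LT]). The link is applied to a non-regular intermediate cover. Theorem B rests on a perturbation lemma: one very rare long jump can move the pole of the Green function far away while almost preserving its shape on a given finite set. The use of conjugation to control long jumps is inspired by the switching elements of [FHTV].

## 2. The groups

Let $R$ be the set of infinite binary sequences with finitely many zeros, and let $o=111\ldots$. The first Grigorchuk group $\mathfrak G=\langle a,b,c,d\rangle$ acts faithfully on $R$ on the right. The generator $a$ flips the first digit, and
$$b=(a,c),\qquad c=(a,d),\qquad d=(1,b),$$
where $g=(g_0,g_1)$ means $(ix)g=i(xg_i)$. The set $\{1,b,c,d\}$ is a subgroup fixing $o$. The group $\mathfrak G$ is a torsion group of intermediate growth, and its proper quotients are finite [Gri].

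Apart from loops, the Schreier graph on $R$ is a ray starting at $o$, with its vertices in Gray code order. Its edges are alternately single (labelled $a$) and double (labelled by two of $b,c,d$).

Let $\Lambda$ be a finitely generated group and put $Y=\Lambda\times R$. Let $\mathfrak G$ and $\Lambda$ act on $Y$ by
$$(z,x)g=(z,xg),\qquad (z,x)\xi=\begin{cases}(z\xi,x)&x=o,\\(z,x)&x\ne o,\end{cases}\qquad g\in\mathfrak G,\ \xi\in\Lambda .$$
These permutations generate the permutational wreath product $W(\Lambda)=(\bigoplus_R\Lambda)\rtimes\mathfrak G$. It acts transitively on $Y$. The Schreier graph is a *comb*: the Cayley graph of $\Lambda$ with a ray attached at each vertex.

**Example.** For $\Lambda=\mathbb Z^3$ and the generators $a,b,c,d,\pm e_1,\pm e_2,\pm e_3$, a positive harmonic function can be written down. Let $r:R\to[0,\infty)$ vanish at $o$ and increase along the ray by $1,\frac12,1,\frac12,\dots$. Its graph Laplacian is $\mathbf 1_{x=o}$. Let $\gamma>0$ be the Green function of $\mathbb Z^3$, normalized to have graph Laplacian $-\mathbf 1_{z=0}$. Then
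$$h(z,x)=\gamma(z)+\mathbf 1_{z=0}\,r(x)$$
is harmonic on $Y$, because the two sources cancel at $(0,o)$. Hence $g\mapsto h((0,o)g)$ is a non-constant positive harmonic function for simple random walk on $W(\mathbb Z^3)$.

The following lemma is due, with a sharper exponent, to Bartholdi and Erschler [BE]. We include a short proof by Grigorchuk's contraction method.

**Lemma 2.1.** *If $\Lambda$ has subexponential growth, then $W(\Lambda)$ has intermediate growth. Balls of radius $n$ in $W(\mathbb Z^3)$ have at most $\exp(Cn^{0.84})$ elements.*

*Proof.* The growth is superpolynomial because $\mathfrak G$ is a quotient.

The group $\Lambda$ commutes with $b,c,d$. Put $D=\Lambda\times\{1,b,c,d\}$, and call $(\xi,v)\in D$ *inactive* if $v\in\{1,d\}$. The first digit splits $Y$ into two copies $Y_0,Y_1$ of itself, which $a$ exchanges. An element $(\xi,v)$ acts on $Y_0$ trivially if it is inactive, and as $a$ otherwise. It acts on $Y_1$ as $(\xi,v')$, where $1'=1$, $b'=c$, $c'=d$, $d'=b$.

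Thus a word in the alphabet $\{a\}\sqcup D$ has two *section words*, describing its action on the two copies. Each $D$-letter contributes a $D$-letter to one section and, unless it is inactive, an $a$ to the other. After forming sections, merge adjacent $D$-letters by multiplying them. Make no other simplification.

Start with a word of length at most $n$ in the generators and iterate. Let $n_j$ be the total number of $D$-letters in the $2^j$ words at level $j$, and let $i_j$ be the number of inactive ones. A merged word has at most one more $D$-letter than it has $a$'s, so
$$n_{j+1}\le n_j-i_j+2^{j+1}.$$
At most $2(n_j-n_{j+3})$ of the $D$-letters at level $j$ take part in a merger during the next three steps. Each of the others is inactive at one of the levels $j,j+1,j+2$. Therefore $i_j+i_{j+1}+i_{j+2}\ge2n_{j+3}-n_j$. Together these inequalities give $n_{j+3}\le\frac23n_j+5\cdot2^j$, and hence
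$$n_{3k}\le \ell:=\lfloor(2/3)^kn\rfloor+8^k .$$

The original element is determined by its action on the first $3k$ digits and by its $8^k$ section words. There are at most $2^{8^k}\le2^\ell$ choices for the former. After cancelling pairs $aa$, the section words have total length at most $3\ell$. So there are at most $C^\ell$ choices for them if the $\Lambda$-components are ignored.

The $\Lambda$-components have total length at most $n$. For any $\tau>0$, they can therefore be chosen in at most $e^{\tau n}\Theta(\tau)^\ell$ ways, where $\Theta(\tau)=\sum_{\xi\in\Lambda}e^{-\tau|\xi|}<\infty$. Consequently
$$\log\#\{g:|g|\le n\}\le\tau n+\ell\,\bigl(C+\log\Theta(\tau)\bigr).$$
Divide by $n$ and let $n\to\infty$, then $k\to\infty$, then $\tau\to0$. This proves subexponential growth.

For $\Lambda=\mathbb Z^3$, take $\tau=1/n$ and $12^k\le n<12^{k+1}$. The bound becomes $O(n^{\log8/\log12}\log n)$, and $\log8/\log12<0.84$. ∎

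## 3. Proof of Theorem A

Let a group $\Gamma$ with finite symmetric generating set $S$ act transitively on the right on a set $Y$, and fix $y_0\in Y$. The Schreier graph is transient if and only if
$$\phi(y_0)^2\le C\sum_{y\in Y}\sum_{s\in S}(\phi(ys)-\phi(y))^2\tag{3.1}$$
for all finitely supported $\phi$ [W, §2]. Neither this condition nor the number of ends depends on $S$ or $y_0$.

**Proposition 3.1.** *If a finitely generated group $\Gamma$ has a transient Schreier graph with at least two ends, then $\Gamma$ has properties 1 and 2 of Theorem A.*

This implies Theorem A. Take $\Lambda=\mathbb Z^3$ or $\Lambda=\mathfrak G$. Both are transient, the latter by Varopoulos' theorem [VSC]. The comb contains the Cayley graph of $\Lambda$, so it satisfies (3.1). Removing the base of one tooth separates two infinite sets. Lemma 2.1 gives the growth. Finally, $W(\mathfrak G)$ is an extension of one torsion group by another, so it is torsion.

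We use these standard facts about a Hörmander diffusion operator $L$.

* The operators $L-\lambda$ and their formal adjoints are hypoelliptic [H].
* The strong maximum principle holds. Nonnegative solutions of $Lu=0$ on a connected open set satisfy Harnack's inequality on compact subsets [Bo]. In particular, a family of such solutions that is bounded at one point is precompact for locally uniform convergence.
* The diffusion on the closed manifold $N$ has an invariant probability measure. Its density is smooth and positive, by hypoellipticity and the strong maximum principle for the adjoint.
* On sufficiently small Carnot–Carathéodory balls $B$, we have $\int_B|\phi-\phi_B|^2\le C\int_B\sum_{j\ge1}(X_j\phi)^2$, where $\phi_B$ is the mean [J].

*Proof of Proposition 3.1.* We treat the two settings together.

In the continuous setting, let $H$ be the stabilizer of $y_0$ and put $Z=H\backslash M$. This is a cover of $N$ whose fibre over a base point $p$ is $Y$, with monodromy given by the action of $\Gamma$. Let $m$ be the lift of the invariant measure, and put $\mathcal E(\phi)=\int\sum_{j\ge1}(X_j\phi)^2\,dm$.

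In the discrete setting, let $Z=Y$ with counting measure $m$, and put
$$Lu(y)=\sum_g\mu(g)(u(yg)-u(y)),\qquad \mathcal E(\phi)=\tfrac12\sum_{y,g}\mu(g)(\phi(yg)-\phi(y))^2 .$$
Here "compact" means finite, and smoothness is no condition. Harnack's inequality and the strong maximum principle follow from irreducibility.

In both settings, invariance of $m$ gives $\mathcal E(\phi)=-\int\phi L\phi\,dm$ for $\phi\in C_c^\infty(Z)$. It suffices to find a non-constant positive solution of $Lh=0$ on $Z$ and lift it.

**Step 1.** *For every compact $K\subset Z$,*
$$\int_K\phi^2\,dm\le C_K\,\mathcal E(\phi)\qquad(\phi\in C_c^\infty(Z)).\tag{3.2}$$

In the discrete setting this is (3.1). In the continuous setting, cover $N$ by finitely many balls $B_i$ satisfying the Poincaré inequality, with $p\in B_0$. Take them so small that the union of any two intersecting balls lies in a simply connected chart.

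If two lifted balls $B,B'\subset Z$ meet, their intersection is a lift of some $B_i\cap B_j$, so its measure is bounded below. Hence
$$|\phi_B-\phi_{B'}|^2\le C\int_{B\cup B'}\sum_{j\ge1}(X_j\phi)^2\,dm.\tag{3.3}$$
Let $\bar\phi(y)$ be the mean of $\phi$ over the lift of $B_0$ containing $y\in Y$. For each $s\in S$, choose a loop at $p$ representing $s$ and a finite chain of balls along it. Apply (3.3) along all lifts of these chains. Each lifted ball is used a bounded number of times, so
$$\sum_{y,s}(\bar\phi(ys)-\bar\phi(y))^2\le C\mathcal E(\phi).$$
By (3.1), $\bar\phi(y_0)^2\le C\mathcal E(\phi)$. Chaining (3.3) gives a bound of the same form for the mean over any fixed lifted ball. The Poincaré inequality now gives (3.2).

**Step 2: potentials.** Let $0\le f\in C_c^\infty(Z)$ with $f\not\equiv0$. For $\lambda>0$ put
$$v_\lambda=\int_0^\infty e^{-\lambda t}T_tf\,dt,$$
where $T_t$ is the Markov semigroup of $L$ on $Z$. This function is nonnegative, bounded and smooth, and $(\lambda-L)v_\lambda=f$.

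It is also integrable and tends to zero at infinity. In the discrete setting this holds because $\sum v_\lambda=\lambda^{-1}\sum f$. In the continuous setting, the diffusion on $Z$ is the lift of the diffusion on $N$, and lifting a path gives a bijection between fibres. So the sum of $v_\lambda$ over fibres equals the resolvent on $N$ applied to the sum of $f$ over fibres, which is a continuous function. Integrability follows, and Dini's theorem gives the decay at infinity.

Choose cutoffs $\chi_n\in C_c^\infty(Z)$ with $0\le\chi_n\le1$, eventually equal to $1$ on each compact set. In the continuous setting, take partial sums of a lifted partition of unity, so that their derivatives are uniformly bounded. Integration by parts then gives
$$\mathcal E(\chi_nv_\lambda)=-\int\chi_n^2v_\lambda Lv_\lambda\,dm+\int \rho_nv_\lambda^2\,dm,$$
where the functions $\rho_n$ are uniformly bounded and vanish wherever $\chi_n$ is locally constant. Since $v_\lambda\in L^2$ and $-v_\lambda Lv_\lambda\le fv_\lambda$, we get
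$$\limsup_n\mathcal E(\chi_nv_\lambda)\le\int fv_\lambda\,dm .$$
In the discrete setting the same inequality follows from continuity of $\mathcal E$ on $\ell^2$.

By (3.2), $\|v_\lambda\|_{L^2(K)}\le C_K\|f\|_2$ for every compact $K\supset\operatorname{supp}f$. As $\lambda\downarrow0$, the functions $v_\lambda$ therefore increase to a locally square-integrable distributional solution of $Lv=-f$. Let $\mathcal Gf$ be its smooth representative. Then $v_\lambda\le \mathcal Gf$ everywhere and $v_\lambda\to\mathcal Gf$ almost everywhere. Also $\mathcal Gf>0$, by the strong maximum principle.

**Step 3: comparison across a cut.** The space $Z$ is quasi-isometric to the Schreier graph, so it has at least two ends. Choose a compact set $K$ with $Z\setminus K=U_1\sqcup U_2$, where the $U_i$ are open and not relatively compact. In the discrete setting, require also that no step of the walk leads from one $U_i$ to the other.

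Fix $0\le f_0\in C_c^\infty(Z)$ that is strictly positive on $K$. Scale it so that $u_0=\mathcal Gf_0$ satisfies $\min_Ku_0=1$. We claim that, if $f$ is supported in $U_1$, then
$$\mathcal Gf\le\bigl(\max_K\mathcal Gf\bigr)\,u_0\quad\text{on }U_2.\tag{3.4}$$

Put $\psi=(\max_K\mathcal Gf)u_0-v_\lambda$. Then $\psi\ge0$ on $K$, $\liminf\psi\ge0$ at infinity, and $(\lambda-L)\psi\ge0$ on $U_2$. If $\psi$ were negative somewhere in $U_2$, it would attain a negative minimum over $K\cup U_2$ at a point of $U_2$. At that point $(\lambda-L)\psi<0$, a contradiction. Letting $\lambda\downarrow0$ proves (3.4).

**Step 4: conclusion.** Choose nonzero $0\le f_n\in C_c^\infty(U_1)$ whose supports leave every compact set. By Harnack's inequality, a subsequence of $\mathcal Gf_n/\max_K\mathcal Gf_n$ converges locally uniformly to a positive solution $h_1$ of $Lh_1=0$. It satisfies $\max_Kh_1=1$, and $h_1\le u_0$ on $U_2$ by (3.4). Exchanging $U_1$ and $U_2$ gives a positive solution $h_2$ with $\max_Kh_2=1$ and $h_2\le u_0$ on $U_1$.

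Suppose both are constant. Then both equal $1$, so $u_0\ge1$ on all of $Z$. Thus $u_0$ attains its global minimum at a point of $K$, where $Lu_0\ge0$. But $Lu_0=-f_0<0$ on $K$. So one of $h_1,h_2$ is non-constant. ∎

## 4. Moving the pole of the Green function

In this section $\Gamma$ is an infinite, finitely generated ICC group, meaning that every nontrivial conjugacy class is infinite. A sequence *tends to infinity* if it eventually leaves every finite set. A *weight* is a function $w:\Gamma\to[1,\infty)$ with $w(g^{-1})=w(g)$ and $w(gg')\le w(g)w(g')$.

Fix $\kappa\ge0$ and a finitely supported admissible measure $\mu_0$ with $\mu_0(e)>0$. Let $\mathcal M$ be the set of finitely supported symmetric probability measures $\mu$ with $\mu(e)>0$ and $\mu\ge\mu_0$ on $\Gamma\setminus\{e\}$. For $\mu\in\mathcal M$ put
$$p_t^\mu=e^{-t}\sum_{n\ge0}\frac{t^n}{n!}\mu^{*n},\qquad G_\mu=\int_0^\infty e^{-\kappa t}p^\mu_t\,dt=\sum_{n\ge0}\frac{\mu^{*n}}{(1+\kappa)^{n+1}} .$$

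An infinite ICC group is not virtually nilpotent. By the theorems of Gromov [Gro] and Varopoulos [VSC, Ch. VI], $\Gamma$ therefore satisfies a Nash inequality of every dimension. In dimension $8$ it reads
$$\|\phi\|_2^{5/2}\le C\,\langle(I-P_{\mu_0})\phi,\phi\rangle\,\|\phi\|_1^{1/2}.$$
The Dirichlet form of any $\mu\in\mathcal M$ dominates that of $\mu_0$. So $J(t)=\|p_t^\mu\|_2^2$ satisfies $J'\le-cJ^{5/4}$, which gives
$$\|p_t^\mu\|_2\le\min(1,Ct^{-2})\qquad\text{uniformly in }\mu\in\mathcal M.\tag{4.1}$$
In particular $G_\mu\in\ell^2$. We also use three elementary properties.

* The function $x\mapsto G_\mu(x^{-1}y)$ solves $P_\mu h=(1+\kappa)h$ away from $y$.
* For fixed $k$, both $G_\mu(kx)$ and $G_\mu(xk)$ are at most $C_{k,\mu}G_\mu(x)$. Indeed, $\mu*G_\mu=G_\mu*\mu\le(1+\kappa)G_\mu$.
* $G_\mu(x)<G_\mu(e)$ for $x\ne e$. Indeed, $p^\mu_t(x)\le p^\mu_t(e)$ by symmetry and Cauchy–Schwarz, with strict inequality for small $t$.

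**Lemma 4.1.** *Let $\mu\in\mathcal M$, let $G=G_\mu$, and let $w$ be a weight with $\inf wG=0$. Then there is a sequence $(g_j)$ such that:*

* *(a) $w(g_j)G(g_j)\to0$;*
* *(b) $g_j^{-1}zg_j\to\infty$ for every $z\ne e$;*
* *(c) either $g_jzg_j\to\infty$ for every $z$, or $g_j^2=e$ for every $j$.*

*Proof.* Let $E\subset\Gamma\setminus\{e\}$ be finite. The centralizers of its elements have infinite index. By Neumann's lemma [N], finitely many cosets of infinite-index subgroups cannot cover $\Gamma$. So we can choose $f_0,\dots,f_{|E|^2}$ inductively such that, for each $z\in E$, the conjugates $f_i^{-1}zf_i$ are distinct.

Given any $g$ and any $(z,z')\in E^2$, at most one index $i$ satisfies $(f_ig)^{-1}z(f_ig)=z'$. Hence for some $i$,
$$(f_ig)^{-1}E(f_ig)\cap E=\emptyset .$$
Moreover $w(f_ig)G(f_ig)\le C_E\,w(g)G(g)$, which can be made arbitrarily small by the choice of $g$. Letting $E$ exhaust $\Gamma\setminus\{e\}$ gives (a) and (b).

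Suppose the first alternative in (c) fails. Then, along a subsequence, $g_jz_0g_j$ is constant for some $z_0$. Pass to this subsequence and replace $g_j$ by $g_jz_0$. This preserves (a) and (b), and now $g_j^2$ equals a constant $z_1$. Since $z_1$ commutes with every $g_j$, (b) forces $z_1=e$. ∎

**Lemma 4.2 (moving the pole).** *In the setting of Lemma 4.1, put*
$$\varepsilon_j=\sqrt{G(g_j)/w(g_j)},\qquad \nu_j=\mu+\varepsilon_j(\delta_{g_j}+\delta_{g_j^{-1}}-2\delta_e).$$
*Then $\varepsilon_jw(g_j)\to0$, and $\nu_j\in\mathcal M$ for large $j$. Moreover there is $\theta\in\{1,2\}$ such that*
$$\varepsilon_j^{-1}G_{\nu_j}(kg_j)\longrightarrow\theta\,G(e)\,G(k)\qquad\text{for every }k\in\Gamma.\tag{4.2}$$

*Proof.* By (a),
$$\varepsilon_jw(g_j)=G(g_j)/\varepsilon_j=\sqrt{w(g_j)G(g_j)}\to0 .$$
In particular $\varepsilon_j\to0$, so $\nu_j\in\mathcal M$ for large $j$.

Duhamel's formula gives $\|p_t^{\nu_j}-p_t^\mu\|_2\le\|p_t^{\nu_j}-p_t^\mu\|_1\le4\varepsilon_jt$. By (4.1) and dominated convergence,
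$$\|G_{\nu_j}-G\|_2\to0.\tag{4.3}$$
The resolvent identity is
$$G_{\nu_j}=G+\varepsilon_j\,G*(\delta_{g_j}+\delta_{g_j^{-1}}-2\delta_e)*G_{\nu_j}.$$
For $\kappa>0$ it holds in the algebra $\ell^1(\Gamma)$. For $\kappa=0$ it follows by letting $\kappa\downarrow0$, since the Green functions converge in $\ell^2$ and $\|F*F'\|_\infty\le\|F\|_2\|F'\|_2$.

By the same inequality and (4.3), replacing the last factor $G_{\nu_j}$ by $G$ causes a uniform error $o(\varepsilon_j)$. Evaluating at $kg_j$ gives
$$\frac{G_{\nu_j}(kg_j)}{\varepsilon_j}=\frac{G(kg_j)}{\varepsilon_j}+\sum_{z\in\Gamma}G(kz^{-1})\Bigl[G(g_j^{-1}zg_j)+G(g_jzg_j)-2G(zg_j)\Bigr]+o(1).$$
The first term is at most $C_{k,\mu}G(g_j)/\varepsilon_j$, which tends to zero.

As a function of $z$, the bracket has $\ell^2$ norm at most $4\|G\|_2$. Its three terms converge pointwise, because $G$ vanishes at infinity:

* $G(g_j^{-1}zg_j)\to G(e)\mathbf 1_{z=e}$, by (b).
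* $G(g_jzg_j)$ tends to $0$ in the first case of (c), and equals the preceding term in the second case.
* $G(zg_j)\to0$, since (b) forces $g_j\to\infty$.

So the bracket converges weakly in $\ell^2$ to $\theta G(e)\mathbf 1_{z=e}$. Pairing it with the fixed $\ell^2$ function $z\mapsto G(kz^{-1})$ gives (4.2). ∎

Take $k=x^{-1}y$ in (4.2). It says that a multiple of the perturbed Green function, with the distant pole $yg_j$, converges pointwise to the original Green function with pole $y$. We now iterate this to send the pole to infinity.

**Proposition 4.3.** *Let $w_0\le w_1\le\cdots$ be weights. Assume one of the following:*

* *(I) $\sum_gw_n(g)^{-2}=\infty$ for every $n$;*
* *(II) all $w_n$ equal one weight $w$, and $\sum_gw(g)\mu_0(g)<1+\kappa$.*

*Then for every $\eta>0$ there are $g_n\in\Gamma$ and $\varepsilon_n>0$, with $\sum_n\varepsilon_nw_n(g_n)<\eta$, such that*
$$\mu=\mu_0+\sum_{n\ge0}\varepsilon_n(\delta_{g_n}+\delta_{g_n^{-1}}-2\delta_e)$$
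*is admissible and $P_\mu h=(1+\kappa)h$ has a positive solution invariant under no nontrivial left translation. In particular $\sum_gw_n(g)\mu(g)<\infty$ for every $n$.*

*Proof.* Decrease $\eta$ so that $2\eta<\mu_0(e)$ and, in case (II), so that $\sum w\mu_0+2\eta<1+\kappa$. Enumerate $\Gamma\setminus\{e\}$ as $z_0,z_1,\dots$. We construct the partial sums $\mu_n\in\mathcal M$, together with functions
$$h_n(x)=c_nG_{\mu_n}(x^{-1}y_n),\qquad c_n>0 .$$
Start with $c_0=1$, $y_0=e$, $\eta_{-1}=\eta$ and $E_{-1}=\emptyset$.

Suppose stage $n$ has been reached. We first check that $\inf w_nG_{\mu_n}=0$. In case (I), this holds because $G_{\mu_n}\in\ell^2$ while $1/w_n\notin\ell^2$. In case (II), we have $\sum w\mu_n<1+\kappa$. Submultiplicativity of $w$ and the series for $G_{\mu_n}$ then give $\sum wG_{\mu_n}<\infty$.

Choose a finite set $E_n$ containing $E_{n-1}$, the points $y_n$ and $z_ny_n$, and all $xg$ with $|x|\le n$ and $g\in\operatorname{supp}\mu_n$. Since $h_n$ has a strict maximum at $y_n$, we can choose $\eta_n>0$ with
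$$\eta_n\le\eta_{n-1}/2,\qquad4\eta_n<h_n(y_n)-h_n(z_ny_n).\tag{4.4}$$
Apply Lemma 4.2 to $\mu_n$ and $w_n$, and take a sufficiently late term of the sequence. This gives $g_n$, $\varepsilon_n$, $\mu_{n+1}$, $y_{n+1}=y_ng_n$ and $c_{n+1}$ with
$$\varepsilon_nw_n(g_n)<\eta_n,\qquad|y_{n+1}|>n+1,\qquad|h_{n+1}-h_n|<\eta_n\ \text{ on }E_n .$$
This completes the induction. Since $\sum_{n\ge0}\eta_n\le\eta$, the measure $\mu$ is admissible and satisfies the stated bound.

The functions $h_n$ converge pointwise to a finite function $h\ge0$, and $|h-h_n|\le2\eta_n$ on $E_n$. Fix $x$. For $n\ge\max(1,|x|)$ we have $x\ne y_n$, so $P_{\mu_n}h_n(x)=(1+\kappa)h_n(x)$. Therefore
$$|P_{\mu_n}h(x)-(1+\kappa)h(x)|\le2(2+\kappa)\eta_n\to0 .$$
Off the identity, $\mu_n$ increases to $\mu$, and $\mu_n(e)\to\mu(e)$. By monotone convergence, $P_{\mu_n}h(x)\to P_\mu h(x)$. Hence $P_\mu h=(1+\kappa)h$.

By (4.4), $h(z_ny_n)<h(y_n)$ for every $n$. So no nontrivial left translation fixes $h$. In particular $h\not\equiv0$, and irreducibility gives $h>0$. ∎

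## 5. Proofs of Theorem B and Corollary C

### Conditions 2 and 3 each imply condition 1

Suppose $\Gamma$ is not virtually nilpotent. By theorems of Duguid and McLain (see [FHTV, §1]), it has an infinite ICC quotient $\pi:\Gamma\to\bar\Gamma$.

Let $\mu_0$ be the lazy simple random walk measure on $\Gamma$, with $\mu_0(e)=\frac12$. Give $\bar\Gamma$ the image generating set. We apply Proposition 4.3 to $\pi_*\mu_0$, with $\eta<\frac14$. Lifting each $g_n$ to an element of the same length defines an admissible measure $\mu$ on $\Gamma$ with the same moment bounds. The function $h\circ\pi$ then solves the same equation for $\mu$.

For condition 2, take $\kappa=0$ and $w_n(g)=(1+|g|)^n$. Hypothesis (I) holds, since otherwise $\bar\Gamma$ would have polynomial growth. We obtain an admissible measure with finite moments of all orders and a non-constant positive harmonic function. So condition 2 fails.

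For condition 3, fix any $A>0$, and take $w(g)=e^{A|g|}$ and $\kappa=e^A$. Hypothesis (II) holds, and the resulting measure satisfies $\sum e^{A|g|}\mu(g)<\infty$. Suppose $h\circ\pi$ were invariant under $[\Gamma_0,\Gamma_0]$ for some finite-index subgroup $\Gamma_0$. Then $\pi(\Gamma_0)$ would be an abelian subgroup of finite index in an infinite ICC group, which is impossible. So condition 3 fails.

### Condition 1 implies conditions 2 and 3

This direction is essentially Margulis' theorem [M]. We give the argument to show that it needs no assumption on the tails of $\mu$.

Let $\mu$ be admissible and $\kappa\ge0$. Let $\Gamma_0$ be a normal nilpotent subgroup of finite index, with lower central series $\Gamma_0=\gamma_1\supset\gamma_2\supset\cdots$. By Martin boundary theory [W, §24], every positive solution of $P_\mu h=(1+\kappa)h$ is an integral of minimal ones. (In the recurrent case, all such solutions are constant.) So we may assume that $h$ is minimal. The equation and irreducibility give
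$$h(xg)\le C^{|g|}h(x).\tag{5.1}$$

Suppose $h$ is $\gamma_{k+1}$-invariant, as it is for large $k$. Each $z\in\gamma_k$ has finitely many conjugates modulo $\gamma_{k+1}$. By (5.1),
$$h(zx)=h(x\cdot x^{-1}zx)\le C_zh(x).$$
Minimality gives $h(zx)=\chi(z)h(x)$ for a homomorphism $\chi:\gamma_k\to(0,\infty)$.

If $k\ge2$, let $z=[u,v]$ with $u\in\gamma_{k-1}$ and $v\in\Gamma_0$. Then $z^{\pm n^2}\equiv[u^{\pm n},v^n]$ modulo $\gamma_{k+1}$. By (5.1), $\chi(z)^{\pm n^2}\le C_1^n$ for all $n$, so $\chi(z)=1$. Thus $h$ is $\gamma_k$-invariant. By descending induction, $h$ is $[\Gamma_0,\Gamma_0]$-invariant, which proves condition 3.

The case $k=1$ shows that $r(x,g)=h(xg)/h(x)$ depends only on $g$ and the coset $\Gamma_0x$. Now let $\kappa=0$. Symmetry of $\mu$ and the substitution $(x,g)\mapsto(xg,g^{-1})$ give
$$[\Gamma:\Gamma_0]=\sum_{x\in\Gamma_0\backslash\Gamma}\sum_g\mu(g)\,r(x,g)=\sum_{x\in\Gamma_0\backslash\Gamma}\sum_g\mu(g)\,\frac{r(x,g)+r(x,g)^{-1}}2 .$$
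Hence $r(x,g)=1$ for all $g\in\operatorname{supp}\mu$, and $h$ is constant. This proves condition 2 and completes the proof of Theorem B. ∎

### Proof of Corollary C

The group $\mathfrak G$ has an infinite ICC quotient, and its proper quotients are finite. So $\mathfrak G$ is itself ICC. Erschler and Zheng [EZ] proved that its growth function $V$ satisfies $\log\log V(r)/\log r\to\alpha_0$.

Choose positive $\beta_n<\alpha_0$ increasing to $\alpha_0$, and put $w_n(g)=\exp(|g|^{\beta_n})$. For every $r$,
$$\sum_gw_n(g)^{-2}\ge V(r)e^{-2r^{\beta_n}},$$
and the right side is unbounded in $r$. So hypothesis (I) holds. Apply Proposition 4.3 with $\kappa=0$. ∎
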